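\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\irr}{\textup{Irr}}
\newcommand{\Al}{\textup{\textsf{A}}}
\newcommand{\Sy}{\textup{\textsf{S}}}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\dd}{\mathfrak d}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Asymptotics of the largest character degrees]
{Sharp asymptotics for the largest character degrees of the symmetric
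and alternating groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $G=\Al_n$ and $G=\Sy_n$,
\[
\sum_{\substack{\psi\in\irr(G)\\ \psi(1)<b(G)}}\psi(1)^2
=b(G)^2\exp\Big(2\dd\sqrt n-\frac{1+o(1)}{768\pi^4}\log^4n\Big),
\]
where $b(G)$ is the largest irreducible character degree of $G$ and
$\dd=0.7003\ldots$ is given by an explicit series. This evaluates the
constant in the Vershik--Kerov problem on $b(\Sy_n)$, whose existence
was shown by Aggarwal and Elboim, and determines the next term. We also
show that the multiplicity of the largest degree is $e^{o(\sqrt n)}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group. We write $\irr(G)$ for its set of irreducible
complex characters and $b(G)$ for their largest degree, and we put
\[
\varepsilon(G):=\frac1{b(G)^2}\sum_{\chi\in\irr(G),\ \chi(1)<b(G)}\chi(1)^2 .
\]
I.\,M.~Isaacs \cite{Isaacs} asked whether $\varepsilon$ is bounded away
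from zero on the non-abelian simple groups, and M.~Larsen, G.~Malle and
P.\,H.~Tiep \cite{LMT} proved that it is. Z.~Halasi, C.~Hannusch and
H.\,N.~Nguyen \cite{HHN} then showed that $\varepsilon(\Al_n)>1$ for
$n\ge5$, and that $\varepsilon(\Al_n)$ and $\varepsilon(\Sy_n)$ grow at
least linearly in $n$.

The true growth is tied to the size of $b(\Sy_n)$. A.\,M.~Vershik and
S.\,V.~Kerov \cite{VK} proved that $\log(\sqrt{n!}/b(\Sy_n))$ has order
$\sqrt n$. I.~Pak, G.~Panova and D.~Yeliussizov \cite[Theorem~4.1]{PPY}
combined this with \cite{HHN} to show that $\log\varepsilon(\Sy_n)$ has
the same order. The strongest result to date is that of A.~Aggarwal and
D.~Elboim \cite{AE}: there is a constant $\dd>0$ with
\[
\log\frac{b(\Sy_n)}{\sqrt{n!}}=-\dd\sqrt n+O\Big(\frac{\sqrt n}{\log n}\Big).
\]
They obtain no formula for $\dd$ and see no reason to expect one. They
also speculate that the error should be closer to $O(1)$.

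In this paper we find both the constant and the error. Define
\begin{equation}\label{eq-d}
\dd:=\frac{4\log\pi}{\pi^2}+\sum_{r=2}^\infty
\Big(\frac{4r^2}{\pi^2}-\frac{2r}{\pi}\cot\frac{\pi}{2r}\Big)
\log\frac{r^2}{r^2-1}=0.7003\ldots.
\end{equation}

\begin{theorem}\label{main-1}
Let $G$ be $\Al_n$ or $\Sy_n$. As $n\to\infty$,
\[
\varepsilon(G)\sim\frac{|G|}{b(G)^2}\qquad\text{and}\qquad
\log\varepsilon(G)=2\dd\sqrt n-\Big(\frac1{768\pi^4}+o(1)\Big)\log^4n .
\]
\end{theorem}

Most of the work goes into the corresponding statement for the largest
degree itself.

\begin{theorem}\label{main-2}
As $n\to\infty$,
\[
b(\Sy_n)=\sqrt{n!}\,\exp\Big(-\dd\sqrt n+\Big(\frac1{1536\pi^4}+o(1)\Big)\log^4n\Big).
\]
\end{theorem}

So the error in \cite{AE} is unbounded, although it is only a power of
$\log n$. To pass from Theorem~\ref{main-2} to Theorem~\ref{main-1} we
bound the multiplicity of the largest degree. This multiplicity is
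conjectured to be bounded \cite[Remark~4.2]{PPY}, but Pak and D.~Soskin
\cite{PS} point out that even the estimate $e^{o(\sqrt n)}$ is left open
by \cite{AE}.

\begin{theorem}\label{main-3}
The number of $\chi\in\irr(\Sy_n)$ with $\chi(1)\ge b(\Sy_n)/2$ is at
most $\exp(O(n^{3/8}\log^2n))$.
\end{theorem}

These results are asymptotic. We give no explicit threshold for $n$, so
they do not replace \cite{HHN} for small $n$, and we do not prove that
the multiplicity is bounded.

Let us outline the proof. As in \cite{LS,VK,AE}, we expand the logarithm
of the hook-length product around the limit shape. We first extend it,
with no error, to a convex functional of continuous shapes by randomly
translating the lattice. The idea that convexity and rounding identify a
discrete minimum is that of J.~Hubbard \cite{Hubbard} and of
V.\,L.~Pokrovsky and G.\,V.~Uimin \cite{PU} for one-dimensional lattice
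gases, and it is standard in discrete convex analysis \cite{Murota}. The
value of our functional at the limit shape gives $\dd$. The limit shape
is not quite the minimizer, however. One gains by deforming it near each
point where its slope is a fraction $p/q$ with $q\le n^{1/6}$. The gain
is proportional to $q^{-2}\log^3(\sqrt n/q^3)$, and the sum of these
gains is the term $\log^4n$. The main difficulty is to show that nothing
more can be gained.

Section~\ref{sec-prelim} fixes notation. The functional is introduced in
Section~\ref{sec-functional}, its linear part is analysed in
Section~\ref{sec-linear}, and its minimum is found in
Section~\ref{sec-min}. Theorem~\ref{main-2} is proved in
Section~\ref{sec-2}, and Theorems~\ref{main-1} and~\ref{main-3} in
Section~\ref{sec-13}.

\section{Preliminaries}\label{sec-prelim}

We write $X\lesssim Y$ for $X=O(Y)$, and $t_+=\max(t,0)$.

Let $H(\la)$ be the product of the hook lengths of a partition $\la$ of
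$n$. The corresponding character of $\Sy_n$ has degree
$\chi_\la(1)=n!/H(\la)\le\sqrt{n!}$, so that
\begin{equation}\label{eq-trivial}
2\log H(\la)\ge n\log n-n .
\end{equation}
If $\la$ has at most $N$ parts and $y_i=\la_i+N-i$, then
\begin{equation}\label{eq-rows}
\log H(\la)=\sum_{i\le N}\log y_i!-\sum_{i<j\le N}\log(y_i-y_j).
\end{equation}
The boundary of the Young diagram is encoded, up to translation, by an
integer sequence $(m_i)_{i\in\ZZ}$ whose increments lie in $\{0,1\}$ and
are $0$ far to the left and $1$ far to the right. The nodes of $\la$
correspond to the pairs $i<j$ with increment $1$ at $i$ and $0$ at $j$,
and the hook length is $j-i$. We normalize so that $m_i=i_+$ for large
$|i|$, and let $f_\la$ be the linear interpolation of $(m_i)$. Then
$f_\la-x_+$ is supported in $[-n,n]$ and lies between $0$ and $\sqrt n$.

Let $B(t)=\{t\}(1-\{t\})$, and let $\beta=B'=1-2\{t\}$ off $\ZZ$ and
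$\beta=0$ on $\ZZ$. The function $P(t)=t^2+B(t)$ is the linear
interpolation of the squares of the integers. Put
\[
D(a,v):=P(a+v)-P(a)-(2a+\beta(a))v=v^2+B(a+v)-B(a)-\beta(a)v .
\]
This is non-negative and convex in $v$. For $a\notin\ZZ$ we have
$D=2\sum_{k\in\ZZ}D_k$, where
\[
D_k(a,v):=(a+v-k)_+-\mathbf 1_{a>k}\,(a+v-k)
\]
equals $|a+v-k|$ if $k$ is between $a$ and $a+v$, and $0$ otherwise. For
$a\in\ZZ$ the same description holds with the term $k=a$ halved.

Let $J_1=\log\pi$ and $J_r=-\log(1-r^{-2})$ for real $r\ge2$. Thus
$r^{-2}\le J_r=r^{-2}+O(r^{-4})$. Let $\Log$ be the even function which
is linear between consecutive integers, with $\Log0=-\log2\pi$ and
$\Log k=\log k$ for $k\ge1$. Its second difference at $r\ge1$ is $-J_r$,
so telescoping gives, locally uniformly in $t$,
\begin{equation}\label{eq-tele}
\sum_{r=1}^RJ_r(r-|t|)_+=\log R-1-\Log t+o(1)\qquad(R\to\infty).
\end{equation}
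The function $\gamma(t)=\Log t-\log|t|$ is integrable and is $O(t^{-2})$.
By Stirling's formula, $\int_0^\infty\gamma=0$.

Throughout, $\theta$ is a large parameter and $L=\log\theta$. Define
\[
T(x)=\pi\sqrt{4\theta^2-x^2},\qquad \rho(x)=\frac12+\frac1\pi\arcsin\frac x{2\theta}
\qquad(|x|\le2\theta),
\]
so that $\rho'=1/T$. Extend $\rho$ by $0$ to the left and by $1$ to the
right, and let $\Om(x)=\int_{-\infty}^x\rho$. This is the limit shape of
\cite{LS,VK}, and $\int(\Om-x_+)\,dx=\theta^2$. We use two classical
evaluations. The potential $\int\log|x-y|\rho'(y)\,dy$ equals
$\log\theta$ for $|x|\le2\theta$ and is larger elsewhere, and
\begin{equation}\label{eq-hook}
\iint_{x<y}\log(y-x)\rho(x)(1-\rho(y))\,dx\,dy=\theta^2(\log\theta-\tfrac12);
\end{equation}
see \cite[Chapter~1]{Romik}. From $x=-2\theta\cos\pi\rho(x)$ and the
formula for a difference of cosines we get
\begin{equation}\label{eq-lip}
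|\rho(y)-\rho(x)|\le\pi|y-x|/T(x)\qquad(|x|<2\theta,\ y\in\RR).
\end{equation}

Finally, we need two tools from analysis. By \cite{Vaaler}, for each
integer $N\ge1$ there are trigonometric polynomials $V_1,V_2$ of degree
at most $N$ with $|\beta-V_1|\le V_2$. Here $V_1$ has no constant term
and its $j$th coefficient is $O(1/|j|)$, while all coefficients of $V_2$
are $O(1/N)$. The second tool is Calder\'on's formula
\cite[Chapter~1]{FJW}. There are smooth even functions $g,W$, supported
in $[-1,1]$ and $[-2,2]$ respectively, with $\int g=0$ and $\int W=1$,
such that every compactly supported Lipschitz function $u$ satisfies
\begin{equation}\label{eq-cald}
u-W_s*u=\int_0^s\!\!\int_\RR u[z,\ell]\,g_{z,\ell}\,\frac{dz}\ell\,\frac{d\ell}\ell .
\end{equation}
Here $W_s(x)=s^{-1}W(x/s)$, $g_{z,\ell}(x)=g((x-z)/\ell)$ and
$u[z,\ell]=\ell^{-1}\int ug_{z,\ell}$. We also fix a smooth
non-increasing function $\kappa$ on $[0,\infty)$, equal to $1$ on $[0,1]$
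and to $0$ on $[2,\infty)$.

\section{A functional on profiles}\label{sec-functional}

A \emph{profile} is a Lipschitz function $f$ with $0\le f'\le1$ and
$f(x)=x_+$ for large $|x|$. Write $\Delta_rf(x)=f(x+r)-f(x)$, and set
\begin{align*}
\cA(f)&:=\int(f-x_+)\,dx=\iint_{x<y}f'(x)(1-f'(y))\,dx\,dy,\\
\cH(f)&:=2\iint_{x<y}\Log(y-x)f'(x)(1-f'(y))\,dx\,dy
+\sum_{r\ge1}J_r\Big(\int B(\Delta_rf)\,dx-\frac r6\Big).
\end{align*}
The last bracket vanishes for $f=x_+$, and hence is bounded in $r$ for
each $f$.

\begin{lemma}\label{lem-round}
For each profile $f$ there is a random partition $\la$ with
$\EE|\la|=\cA(f)$ and $\EE\,2\log H(\la)=\cH(f)$. Moreover
$\cH(f_\nu)=2\log H(\nu)$ for every partition $\nu$.
\end{lemma}

\begin{proof}
Take $s,t$ independent and uniform in $[0,1)$, and let $\la$ be encoded
by $m_i=\lfloor f(i+t)+s\rfloor$. The product
$\Delta_rm_i(r-\Delta_rm_i)$ counts the pairs of unequal increments in a
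window of length $r$. If $\la$ has $N_d$ hooks of length $d$, then there
are $2N_d+d$ such pairs at distance $d$ in the whole sequence. Hence
\[
\sum_i\Delta_rm_i(r-\Delta_rm_i)=\frac{r^3-r}6+2\sum_dN_d(r-d)_+ .
\]
The continuous version of this count is
\begin{equation}\label{eq-count}
\int\Delta_rf\,(r-\Delta_rf)\,dx=\frac{r^3}6+2\iint_{x<y}(r-(y-x))_+f'(x)(1-f'(y))\,dx\,dy .
\end{equation}
Given $t$, the integer $\Delta_rm_i$ has mean $\Delta_rf(i+t)$ and is one
of the two integers adjacent to this mean. Its second moment is therefore
$P(\Delta_rf(i+t))$. It follows that
\[
2\,\EE\sum_dN_d(r-d)_+=2\iint_{x<y}(r-(y-x))_+f'(x)(1-f'(y))
-\Big(\int B(\Delta_rf)-\frac r6\Big).
\]
Dividing by $r$ and letting $r\to\infty$ gives the first identity.
Multiplying by $J_r$, summing, and using \eqref{eq-tele} gives the second.
If $f=f_\nu$, then $m_i$ is $f_\nu(i)$ for all $i$ or $f_\nu(i+1)$ for
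all $i$, so $\la=\nu$.
\end{proof}

Consequently
\begin{equation}\label{eq-Gamma}
\Gamma(\theta):=\min_\la\big(2\log H(\la)-2|\la|\log\theta\big)
=\min_f\big(\cH(f)-2\cA(f)\log\theta\big),
\end{equation}
where $\la$ runs over the partitions of all sizes. Since
$\Gamma(\theta)\le0$, \eqref{eq-trivial} shows that every minimizing
partition has $|\la|\le3\theta^2$.

Put $a_r=\Delta_r\Om$, and for compactly supported $u$ define
\[
\cL(u):=\sum_{r\ge1}J_r\int\beta(a_r)\Delta_ru\,dx,\qquad
\cD(u):=\sum_{r\ge1}J_r\int D(a_r,\Delta_ru)\,dx\ge0 .
\]

\begin{proposition}\label{prop-expand}
If $f=\Om+u$ is a profile and $\|u\|_\infty\lesssim\theta$, then
\[
\cH(f)-2\cA(f)\log\theta=-\theta^2+2\dd\theta+\cL(u)+\cD(u)+\mathcal V(u)+O(L^2),
\]
where $\mathcal V(u)\ge0$, and $\mathcal V(u)=0$ if $u$ is supported in
$[-2\theta,2\theta]$.
\end{proposition}

\begin{proof}
When $\Om$ is replaced by $f$, the left side of \eqref{eq-count}
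increases by
\[
2\iint u(x)(r-|x-y|)_+\rho'(y)\,dx\,dy-\int(\Delta_ru)^2\,dx .
\]
Summing against $J_r$ and using \eqref{eq-tele}, we obtain
\[
\cH(f)-\cH(\Om)=2\int u\cdot(\Log*\rho')+\cL(u)+\cD(u).
\]
Let $\mathcal V(u)=2\int u\cdot(\log|\cdot|*\rho'-\log\theta)$. This has
the stated properties, because $u\ge0$ outside $[-2\theta,2\theta]$. As
$\int\gamma=0$ and $|u'|\le1$,
\[
\int u\cdot(\gamma*\rho')=\iint\gamma(t)\rho'(x)(u(x+t)-u(x))\,dx\,dt
\lesssim\int|\gamma(t)|\min(|t|,\theta)\,dt\lesssim L .
\]

It remains to evaluate $\cH(\Om)$. The function
$t\mapsto\int\rho(x)(1-\rho(x+t))\,dx$ differs from its value at $0$ by
at most $\min(t,4\theta)$ for $t\ge0$. So replacing $\Log$ by $\log$
again costs $O(L)$, and \eqref{eq-hook} applies.

In the series, the terms with $r>\theta$ contribute $O(1)$, since the
bracket is $O(\theta)$. The terms $r/6$ with $r\le\theta$ contribute
$O(L)$. For $r\le\theta$ and $0<\alpha<1$, define $X_r(\alpha)$ and
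$X(\alpha)$ by $a_r(X_r)=r\alpha$ and $\rho(X)=\alpha$. Then
$X\in[X_r,X_r+r]$, and
\[
\int B(a_r)\,dx-\int B(r\rho)\,dx=\int_0^1B(r\alpha)\,d(X_r-X).
\]
Now $1/X_r'$ is the mean of $\rho'$ on $[X_r,X_r+r]$. Hence
$X_r'/X'=1+O(r/d)$ whenever $d=2\theta-|X|\ge2r$. On the remaining range
both $X_r$ and $X$ vary by $O(r)$. So the difference above is $O(rL)$,
and its sum against $J_r$ is $O(L^2)$. Finally, two integrations by parts
give
\[
\int B(r\rho)\,dx=2\pi\theta\int_0^1B(r\alpha)\sin\pi\alpha\,d\alpha
=2\theta\Big(\frac{4r^2}{\pi^2}-\frac{2r}\pi\sum_{k=1}^{r-1}\sin\frac{\pi k}r\Big).
\]
The inner sum is $\cot(\pi/2r)$. By \eqref{eq-d},
$\sum_{r\le\theta}J_r\int B(r\rho)=2\dd\theta+O(1)$.
\end{proof}

Fix a profile $\Om+u$. For $y-x\in\ZZ$ let
$D[x,y]=D(\Om(y)-\Om(x),u(y)-u(x))$, which is symmetric in $x,y$. Define
a measure on $\RR^2$, and its local densities, by
\[
\mm(S):=\int_0^1\sum_{x,y\in t+\ZZ}\mathbf 1_S(x,y)D[x,y]\,dt,\qquad
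\cD(z,\ell):=\ell^{-2}\mm\big([z-2\ell,z+2\ell]^2\big).
\]
Then $\cD(u)=\int_{x<y}J_{y-x}\,d\mm$. Since $J_r\ge r^{-2}$, Fubini's
theorem gives
\begin{equation}\label{eq-carleson}
\iint\cD(z,\ell)\,\frac{dz}\ell\,\frac{d\ell}\ell\lesssim\cD(u).
\end{equation}

The function $D(a,v)$ usually vanishes for small $v$. On average,
however, it is as large as $v^2$.

\begin{lemma}\label{lem-coercive}
Let $p_1,p_2$ be finitely supported probability measures on a coset
$t+\ZZ$. Suppose that $|\int\beta(\Om+s)\,dp_i|\le\delta$ for $i=1,2$ and
all real $s$. Then
\[
\Big(\Big|\int u\,dp_2-\int u\,dp_1\Big|-\delta\Big)_+^2\le\iint D[x,y]\,dp_1(x)\,dp_2(y).
\]
\end{lemma}

\begin{proof}
Both $u$ and $D[x,y]$ are the averages over $s\in[0,1)$ of the
corresponding quantities for $\lfloor\Om+u+s\rfloor$. By Jensen's
inequality we may therefore assume that $\Om+u$ is integer valued on the
coset. Let $u_i=\int u\,dp_i$, and assume $u_2\ge u_1$. Since
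$D(a,v)\ge2\sum_{k>a}(a+v-k)_+$,
\[
D[x,y]\ge2\,\#\{(i,j)\in\ZZ^2:i\ge1,\ j\ge0,\ i+j<u(y)-u(x)\}.
\]
We have $\lceil v\rceil=v+\frac12+\frac12\beta(v-0)$ and
$u\equiv-\Om\pmod1$. So the $p_i$-mean of $\lceil c\pm u\rceil$ is at
least $c\pm u_i+\frac12-\frac\delta2$ for every real $c$. Put
$c=u_2-\frac12-\frac\delta2$. Counting the $i$ and averaging over $y$
gives
\[
\int D[x,y]\,dp_2(y)\ge2\sum_{j\ge0}(c-u(x)-j)_+
=2\int_0^\infty\lceil c-u(x)-\tau\rceil_+\,d\tau .
\]
The mean of this over $x$ is at least
$2\int_0^\infty(u_2-u_1-\delta-\tau)_+\,d\tau=(u_2-u_1-\delta)_+^2$.
\end{proof}

\section{The linear term}\label{sec-linear}

The function $a_r$ increases strictly from $0$ to $r$ on
$[-2\theta-r,2\theta]$. For real $k\in[0,r]$ let $x_{r,k}$ be the point
of this interval where $a_r=k$, and let $I_{r,k}=[x_{r,k},x_{r,k}+r]$.
Integration by parts gives
\begin{equation}\label{eq-parts}
\cL(w)=-2\sum_{r\ge1}J_r\Big(\sideset{}{'}\sum_{k=0}^r\int_{I_{r,k}}w-\int_0^r\!\!\int_{I_{r,k}}w\,dx\,dk\Big),
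\end{equation}
where the prime halves the terms $k=0$ and $k=r$.

A pair of integers $(r,k)$ with $0<k<r$ is called a \emph{crossing}, and
$k/r$ is its \emph{slope}. Fractions $\xi=p/q$ and $\xi'=p'/q'$ are
always in lowest terms. For $0<\xi<1$ define $x_\xi$ by $\rho(x_\xi)=\xi$,
and put
\[
T_\xi=T(x_\xi)/100\le\theta,\qquad\ell_\xi=\sqrt{T_\xi/q}.
\]
Note that $x_{k/r}\in I_{r,k}$. By \eqref{eq-lip}, for $\xi\ne\xi'$,
\begin{equation}\label{eq-sep}
|x_\xi-x_{\xi'}|\ge\frac{30\max(T_\xi,T_{\xi'})}{qq'},\qquad
2\theta-|x_\xi|\ge\frac{30T_\xi}q .
\end{equation}
A crossing of slope $\xi$ is \emph{principal at scale $\ell$} if
$qr\max(r,\ell)\le T_\xi$. The principal part of $\cL$ is
\[
\cL^\sharp(u):=-2\sum_\xi\ \sum_{\substack{k/r=\xi\\ r\le\ell_\xi}}J_r\int_{I_{r,k}}\big(u-W_{T_\xi/(qr)}*u\big).
\]
The aim of this section is the following estimate.

\begin{proposition}\label{prop-linear}
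Let $u=f_\la-\Om$ with $|\la|\le3\theta^2$. Then
\[
|\cL(u)|\lesssim L^4+L^2\cD(u)^{1/2}\qquad\text{and}\qquad
|\cL(u)-\cL^\sharp(u)|\lesssim L^3+L^{3/2}\cD(u)^{1/2}.
\]
\end{proposition}

A \emph{bump} at $(z,\ell)$ is a smooth function $w$ supported in
$[z-2\ell,z+2\ell]$ with $w^{(i)}=O_i(\ell^{-i})$ for all $i\ge0$. We
call $(z,\ell)$ \emph{interior} if $\ell\ge2$ and $2\theta-|z|\ge10\ell$.
We shall use the following observation.

\smallskip
\noindent$(*)$ \emph{Let $\ell\ge2$, and suppose that some crossing of
slope $\xi$ is principal at scale $\ell$ and that its interval meets
$[z-2\ell,z+2\ell]$. Then $(z,\ell)$ is interior, $T(z)\asymp T_\xi$, and
all such crossings have slope $\xi$.}
\smallskip

The first two claims follow from \eqref{eq-sep}, because
$|z-x_\xi|\le3\max(r,\ell)\le3T_\xi/q$. Given a second such crossing
$(r',k')$, put $S=\max(r,r',\ell)$. Then $qq'S\le\max(T_\xi,T_{\xi'})$
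and $|x_\xi-x_{\xi'}|\le6S$, so $\xi=\xi'$ by \eqref{eq-sep}.

For interior $(z,\ell)$ write $\rho_0=\rho(z)$ and $M=T(z)/\ell\ge30$. On
$|X|\le6$ the function $\tilde\rho(X)=M(\rho(z+\ell X)-\rho_0)$ satisfies
$\tilde\rho'\asymp1$, and each of its derivatives is bounded. Give
$\ZZ^2$ the norm
\[
\|(j,l)\|=\max(|j|,M|j\rho_0-l|),
\]
and let $\mu=\mu(z,\ell)$ be the least norm of a non-zero vector. By
Minkowski's theorem $\mu\le\sqrt M$, so $\mu$ is attained at some
$v_0=(q_0,p_0)$ with $q_0\ge1$. Vectors that are not multiples of $v_0$
will be called \emph{transversal}. As $|\det(v_0,v)|\le2\mu\|v\|/M$, the
transversal vectors of norm at most $R$ lie on $O(\mu R/M)$ lines
parallel to $v_0$. Thus they have norm at least $M/2\mu$, and there are
$O(R^2/M)$ of them. In particular,
\begin{equation}\label{eq-lattice}
\sum_{v\text{ transversal}}\|v\|^{-3}\lesssim\frac\mu{M^2},\qquad
\sum_{v\ne0}\|v\|^{-3}\lesssim\mu^{-3}.
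\end{equation}
Fix $A\ge3$ (we take $A=3$ except in Lemma~\ref{lem-upper}), and put
\[
\delta=\delta(z,\ell):=\frac1\ell+\sum_{1\le j\le\min(\ell,M/\ell)}\frac1j\big(1+\ell\dist(j\rho_0,\ZZ)\big)^{-A}.
\]

\begin{lemma}\label{lem-bump}
Let $w$ be a bump at an interior point $(z,\ell)$.
\begin{enumerate}
\item For all real $s,t$ we have
$\ell^{-1}\big|\sum_{x\in t+\ZZ}w(x)\beta(\Om(x)+s)\big|\lesssim\mu^{-1}+\delta$.
\item We have $\cL(w)=-2\sum J_r\int_{I_{r,k}}w+O(\mu^{-1}+\delta)$, where
the sum is over the crossings with $r\le\ell$ that are principal at scale
$\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Use Vaaler's polynomials of degree
$N=\lfloor\min(\ell,\sqrt M)\rfloor$, majorizing $|w|$ by a smooth
function on a slightly larger interval, and apply Poisson summation. The
expression is at most a constant times
\[
\frac1\ell+\frac1\mu+\sum_{j=1}^N\frac1j\sum_{l\in\ZZ}
\Big|\int w_0(X)e^{2\pi i(j\Om(z+\ell X)-l\ell X)}\,dX\Big|,
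\]
for one of two functions $w_0$ supported in $[-3,3]$ with bounded
derivatives. Put $\alpha_j=j\ell/M$. Up to the factor $2\pi$, the phase
has derivative $\ell(j\rho_0-l)+\alpha_j\tilde\rho(X)$. If
$\ell|j\rho_0-l|\ge C\alpha_j$ with $C$ large, then repeated integration
by parts bounds the integral by $O((1+\ell|j\rho_0-l|)^{-A})$. In every
case it is $O(\min(1,\alpha_j^{-1/2}))$, by the second derivative test.

The terms with $\alpha_j\le1$ therefore contribute $O(\delta)$. For
$\alpha_j>1$ and $v=(j,l)$, the integral is
$O(\alpha_j^{-1/2}(j/\|v\|)^3)$. Summing over the multiples of $v_0$
gives $O(q_0^{-1}(q_0/\mu)^3)=O(1/\mu)$. Summing over the transversal
vectors, with $j^2\le M$ and \eqref{eq-lattice}, gives
$O(\mu/M)=O(1/\mu)$.

(2) We split the sum over $r$ into three ranges. The part of $\cL(w)$
with weight $1-\kappa(r/\ell)$ equals
\[
\int\sum_{x\in y+\ZZ}w(x)\big(1-\kappa(|x-y|/\ell)\big)J_{|x-y|}\,\beta(\Om(x)-\Om(y))\,dy .
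\]
For fixed $y$, the coefficient of $\beta$ is $(\ell+|y-z|)^{-2}$ times a
bump in $x$. So this part is $O(\mu^{-1}+\delta)$ by (1).

Let $R_0\ge2$ be the largest of $\ell,\ell/2,\ell/4,\ldots$ not exceeding
$M/\mu$. For each $R=2^{-i}\ell>R_0$ put
\[
F(r,k)=\big(\kappa(r/R)-\kappa(2r/R)\big)J_r\int_{I_{r,k}}w\qquad(r,k\text{ real}).
\]
With $x_{r,k}=z+\ell X$, the equation for $X$ is
$M(k/r-\rho_0)=\int_0^1\tilde\rho(X+\tau r/\ell)\,d\tau$. By the implicit
function theorem, $F(r,k)=R^{-1}F_0(r/R,M(k-r\rho_0)/R)$, where $F_0$ has
bounded support and bounded derivatives. Apply Poisson summation to
$\sum_{r,k}F(r,k)$. The frequencies that vanish in the variable $k$ give
exactly the integral subtracted in \eqref{eq-parts}. The others
contribute at most a constant times
\[
\frac RM\sum_{v\ne0}\Big(\frac{R\|v\|}M\Big)^{-3}\lesssim\frac{M^2}{R^2\mu^3}.
\]
As $R>M/\mu$, the sum over $R$ is $O(1/\mu)$.

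There remains the part with weight $\kappa(r/R_0)$. The subtracted
integral in \eqref{eq-parts} contributes $O(1/M)$ for each $r$, hence
$O(1/\mu)$ in all. A crossing with $r\le2\ell$ whose interval meets the
support of $w$ has $\|(r,k)\|\asymp r$ and contributes $O(1/r)$. Those in
the present range have $r\lesssim M/\mu$. So do those in the statement,
because for them $r\lesssim M/q$ and $q\gtrsim\mu$. In either sum the
transversal crossings thus have $r\asymp M/\mu$ and number $O(M/\mu^2)$,
so they contribute $O(1/\mu)$. If multiples of $v_0$ occur, then
$q_0\asymp\mu$, and both sums cut them off at a point comparable to
$R_0$. The two sums over these multiples therefore differ by $O(1/q_0)$.
\end{proof}

Now define
\[
c(z,\ell)=\cL(g_{z,\ell}),\qquad
c^\sharp(z,\ell)=-2\sum_{\text{principal at scale }\ell}J_r\int_{I_{r,k}}g_{z,\ell},\qquad
c^\flat=c-c^\sharp .
\]
For interior $(z,\ell)$ we claim that
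\begin{equation}\label{eq-point}
|c^\flat|\lesssim\mu^{-1}+\delta,\qquad|c^\sharp|\lesssim L/\mu .
\end{equation}
By $(*)$, a single slope $p/q$ occurs in $c^\sharp$. The terms with
$r\le\ell$, if there are any, sum to $O(L/q)=O(L/\mu)$. Let $r_0$ be the
least $r>\ell$ that contributes. Then $\mu\le\|(q,p)\|\lesssim qr_0/\ell$,
so the terms with $r>\ell$ sum to $O(\ell/(qr_0))=O(1/\mu)$. Now
\eqref{eq-point} follows from Lemma~\ref{lem-bump}(2).

We also need a bound in the mean. As $\int g=0$, the integral of
$g_{z,\ell}$ over $[x,x+r]$ vanishes unless $x$ or $x+r$ is within $\ell$
of $z$, and it is always $O(\min(r,\ell))$. Let $\tau_r$ be the measure
$da_r$ plus unit masses at $x_{r,0},\ldots,x_{r,r}$. If $Z'$ denotes the
$\ell$-neighbourhood of a set $Z$, then \eqref{eq-parts} gives
\begin{equation}\label{eq-var}
\int_Z\big(|c^\flat|+|c^\sharp|\big)\frac{dz}\ell\lesssim
\sum_{r\ge1}\frac{\min(r,\ell)}{r^2}\,\tau_r\big(Z'\cup(Z'-r)\big).
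\end{equation}
To bound $c^\flat$ alone we may omit the masses of the principal
crossings. Since $\tau_r(I)\lesssim\min(r,|I|)+1$ for an interval $I$, we
have in particular
\begin{equation}\label{eq-total}
\int_{|z|\le2\theta^3}\big(|c^\flat|+|c^\sharp|\big)\frac{dz}\ell\lesssim\ell L
\qquad(0<\ell\le\theta^3).
\end{equation}

\begin{lemma}\label{lem-mean}
Fix $\ell\ge2$. With the integrals taken over interior points,
\[
\int\mu^{-2}\frac{dz}\ell\lesssim L,\qquad
\int|c^\flat|\,\delta\,\frac{dz}\ell\lesssim L^2,\qquad
\int|c^\sharp|\,\delta\,\frac{dz}\ell\lesssim L^3 .
\]
\end{lemma}

\begin{proof}
Let $x^*\in[-2\theta,2\theta]$ be the point where $\rho=p_0/q_0$. As
$|q_0\rho_0-p_0|\le1/2$, we have $T\lesssim T(z)$ between $z$ and $x^*$.
Hence $\mu\gtrsim q_0(1+|z-x^*|/\ell)$. The first integral is therefore
at most a constant times $\sum_{q\lesssim\sqrt\theta}(q+1)/q^2\lesssim L$.

The term $1/\ell$ of $\delta$ is handled by \eqref{eq-total}. For
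$0\le l\le j$ and $1\le2^i\le\ell$, put $\omega=2^i/(j\ell)$ and
$l/j=p/q$. Let $Z=Z(i,j,l)$ be the set of interior $z$ with
$j\le\min(\ell,M/\ell)$ and $|\rho(z)-p/q|\le\omega$. We shall prove that
\begin{equation}\label{eq-arc}
\int_Z|c^\flat|\frac{dz}\ell\lesssim\ell\omega L+\frac1q,\qquad
\int_Z|c^\sharp|\frac{dz}\ell\lesssim\ell\omega L+\frac Lq .
\end{equation}
This suffices, because
$\delta-1/\ell\lesssim\sum_{i,j,l}4^{-i}j^{-1}\mathbf 1_{Z(i,j,l)}$ and
\[
\sum_{j\le\ell}\sum_{l=0}^j\frac1{j^2}\lesssim L,\qquad
\sum_{j\le\ell}\sum_{l=0}^j\frac1{jq}\lesssim\sum_{j\le\ell}\frac1j\sum_{q\mid j}1\lesssim L^2 .
\]

Fix $z_0\in Z$. On $Z$ we have $1/M\le\omega$, so $\rho=p/q+O(\omega)$ on
$Z'$. By \eqref{eq-lip}, $a_r'\lesssim\min(r,\theta)\rho'$ on
$(-2\theta,2\theta)$. Thus $a_r$ varies by $O(\min(r,\theta)\omega)$ on
the convex hull of $Z'$. In the same way it does so on the convex hull of
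$Z'-r$. So $da_r$ contributes $O(\ell\omega L)$ to \eqref{eq-var}. The
point masses with $r>\theta$ contribute $O(\ell\omega+\ell/\theta)$, and
$\ell/\theta\lesssim1/q$.

Consider the masses with $r\le\ell$. They satisfy
$|kq-rp|\lesssim qr\omega$, and the value of $kq-rp$ determines $r$
modulo $q$. So those with $r\asymp R$ and $k/r\ne p/q$ number
$O((R/q+1)qR\omega)$. With weight $1/R$, their total over dyadic $R$ is
$O(\ell\omega L)$, since $q\le\ell$. Those with $k/r=p/q=\xi$ contribute
$O(L/q)$. If such a crossing is not principal, then
$qr\ell>T_\xi\asymp T(z)\ge q\ell^2$ for some $z\in Z$, so $r\asymp\ell$.
The non-principal ones therefore contribute $O(1/q)$.

Finally let $R<r\le2R$ with $\ell\le R\le\theta$. A mass in $Z'$ has
$|k-a_r(z_0)|\lesssim R\omega$. When $r$ increases by one, $a_r(z_0)$
increases by $p/q+O(\omega+R/T(z_0))$. We have $q\le R$, and
$q/T(z_0)\le\omega$ because $j^2\ell\le j\ell^2\le T(z_0)$. Hence $q$
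consecutive values of $a_r(z_0)$ lie within $O(R\omega)$ of a progression
with difference $p/q$, and they account for $O(qR\omega+1)$ masses. This
gives $O(R^2\omega+R/q)$ masses in all. The set $Z'-r$ is treated in the
same way, using $\Om(z_0)-\Om(z_0-r)$. Multiplying by $\ell/R^2$ and
summing over dyadic $R$ gives $O(\ell\omega L+1/q)$, and \eqref{eq-arc}
follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-linear}]
We have $\|u\|_1\lesssim\theta^2$ and
$|\cL(w)|\le\sum_rJ_r\|\Delta_rw\|_1$. Hence
$\cL(W_{\theta^3}*u)=O(1)$. By \eqref{eq-cald}, with integration over
$\ell\le\theta^3$ and $|z|\le2\theta^3$,
\[
\cL(u)=\iint c\,u[z,\ell]\frac{dz}\ell\frac{d\ell}\ell+O(1),\qquad
\cL^\sharp(u)=\iint c^\sharp\,u[z,\ell]\frac{dz}\ell\frac{d\ell}\ell .
\]
Since $|u[z,\ell]|\lesssim\ell$, the range $\ell<2$ contributes $O(L)$ by
\eqref{eq-total}.

For $\ell\ge2$ put $\delta^*=\mu^{-1}+\delta$ at interior points and
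$\delta^*=1$ elsewhere. Then
\begin{equation}\label{eq-coef}
|u[z,\ell]|\lesssim\delta^*+\cD(z,\ell)^{1/2}.
\end{equation}
To see this, write $g_{z,\ell}=w_1-w_2$ with bumps $w_i\ge0$ that are at
least $1$ on $[z-\ell,z+\ell]$. They have the same integral, and the sum
of either over any coset of $\ZZ$ is that integral times
$1+O(\ell^{-2})$. Replacing $u$ by $u-u(z)=O(\ell)$, we see that
normalizing the $w_i$ to probability measures on a coset costs
$O(1/\ell)$. Now apply Lemmas~\ref{lem-coercive} and~\ref{lem-bump}(1),
and average over the cosets.

At interior points, \eqref{eq-point} gives
$|c^\flat|^2\lesssim|c^\flat|\delta^*$, while
$|c^\flat|/\mu\le\eta|c^\flat|^2+\eta^{-1}\mu^{-2}$ for any $\eta>0$.
Taking $\eta$ small, we obtain
\[
|c^\flat|^2+|c^\flat|\delta^*\lesssim\mu^{-2}+|c^\flat|\delta,\qquad
|c^\sharp|^2+|c^\sharp|\delta^*\lesssim L^2\mu^{-2}+|c^\sharp|\delta .
\]

At the other points with $\ell\ge2$ we have $c^\sharp=0$ by $(*)$. If
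$\big||z|-2\theta\big|\le10\ell$, we use the trivial bound
$|c|\le\sum_rJ_r\|\Delta_rg_{z,\ell}\|_1\lesssim L$. If
$z=-2\theta-d$ with $d>10\ell$, then $\Om=0$ near $z$, and
\[
c=-\int_{y>-2\theta}\beta(\Om(y))\sum_{r\ge1}J_r\,g_{z,\ell}(y-r)\,dy .
\]
Comparing the sum with an integral and using $\int g=0$, we find that it
is $O(\ell^2(y-z)^{-3}+\ell^{-1}(y-z)^{-2})$. Thus
$|c|\lesssim\ell^2/d^2+1/(\ell d)$. The case $z=2\theta+d$ is symmetric.

Together with Lemma~\ref{lem-mean}, these bounds give, over
$2\le\ell\le\theta^3$,
\[
\iint\big(|c^\flat|^2+|c^\flat|\delta^*\big)\frac{dz}\ell\frac{d\ell}\ell\lesssim L^3,\qquad
\iint\big(|c^\sharp|^2+|c^\sharp|\delta^*\big)\frac{dz}\ell\frac{d\ell}\ell\lesssim L^4 .
\]
The proposition follows from \eqref{eq-coef}, \eqref{eq-carleson} and the
Cauchy--Schwarz inequality.
\end{proof}

\section{The minimum of the functional}\label{sec-min}

\begin{proposition}\label{prop-min}
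As $\theta\to\infty$,
\[
\Gamma(\theta)=-\theta^2+2\dd\theta-\Big(\frac1{48\pi^4}+o(1)\Big)L^4 .
\]
\end{proposition}

The constant comes from two computations. First, with Euler's function
$\varphi$, partial summation gives
\begin{equation}\label{eq-sum}
\sum_{q^3\le\theta}\frac{\varphi(q)}{q^2}\int_{\sqrt{\theta/q}}^{\theta/q^2}\log^2\frac\theta{q^2s}\,\frac{ds}s
=\frac1{24}\sum_{q^3\le\theta}\frac{\varphi(q)}{q^2}\log^3\frac\theta{q^3}\sim\frac{L^4}{48\pi^2}.
\end{equation}
Second, parametrize the unordered pairs of points by
$(x,y)=(x_\xi\pm se^{-t/2},x_\xi\pm se^{t/2})$, with $s,t>0$ and
independent signs. Then
\[
\frac{dx\,dy}{(x-y)^2}=d\sigma_s\,\frac{ds}s,
\]
where $d\sigma_s$ is $dt/(4\sinh^2(t/2))$ for equal signs and
$dt/(4\cosh^2(t/2))$ for opposite signs. We have
\begin{equation}\label{eq-pi}
\int t^2\,d\sigma_s=2\int_0^\infty\frac{t^2\cosh t}{\sinh^2t}\,dt=\pi^2 .
\end{equation}
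We shall also use the following consequence of \eqref{eq-lip}.

\smallskip
\noindent$(**)$ \emph{At $q$ consecutive points of a coset of $\ZZ$ lying
within $O(T_\xi/q^2)$ of $x_\xi$, the values of $\Om$ are within $O(1/q)$
of a progression with difference $p/q$.}
\smallskip

In the next two proofs $\eta>0$ is small and fixed, and implied constants
may depend on it.

\begin{lemma}\label{lem-lower}
If $\Om+u$ is a profile with $\cD(u)\lesssim L^4$, then
\[
\cL^\sharp(u)+\cD(u)\ge-\Big(\frac1{48\pi^4}+o(1)\Big)L^4 .
\]
\end{lemma}

\begin{proof}
Only fractions with $q^3\le T_\xi$, that is $q\le\ell_\xi$, occur in
$\cL^\sharp$. We consider only these.

\emph{Step 1: the scales below $\ell_\xi$.} Let $k/r=\xi$ with
$r\le\ell_\xi$, and put $G(x)=\int_x^{x+r}u$. Let $\zeta$ increase
linearly from $0$ to $1$ on $I=[x_{r,k}-\ell_\xi,x_{r,k}+\ell_\xi]$. On
$I$ we have
\[
D_k(a_r,\Delta_ru)\ge(\zeta-\mathbf 1_{x>x_{r,k}})(a_r-k+G'),\qquad
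|a_r-k|\lesssim r\ell_\xi/T_\xi .
\]
Integrating by parts,
\[
-2J_rG(x_{r,k})+2J_r\int_ID_k\,dx\ge-\frac{2J_r}{|I|}\int_IG\,dx-O\Big(\frac1{qr}\Big).
\]
The errors sum to $O(L^2)$. Let $S^0$ be the set of pairs having both
entries within $2\ell_\xi$ of $x_\xi$ for some $\xi$. Distinct crossings
use distinct terms $D_k$ of $\cD(u)$. So the integrals of $D_k$ used here
add up to at most the part of $\cD(u)$ that comes from $S^0$.

\emph{Step 2: reduction to radial averages.} For a given $\xi$, let $U(x)$
be the mean of $u$ on $Q_x=[x-q/2,x+q/2)$. By $(**)$ and
Lemma~\ref{lem-coercive}, applied on each coset,
\begin{equation}\label{eq-U}
|U(x)-U(y)|\le O(1/q)+E(x,y),\qquad E(x,y)^2:=q^{-2}\mm(Q_x\times Q_y),
\end{equation}
whenever $x,y$ are within $O(T_\xi/q^2)$ of $x_\xi$. For
$\ell_\xi\le s\le T_\xi/q^2$, an \emph{average at scale $s$} will mean an
integral of $U$ against a real function of integral $1$ and size
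$O(1/s)$, supported within $O(s)$ of $x_\xi$. By \eqref{eq-U}, any two
such averages differ by $O(\Theta_\xi(s))$, where
\[
\Theta_\xi(s)=1/q+\cD(x_\xi,Cs)^{1/2}
\]
for a suitable constant $C$.

By \eqref{eq-sep}, the points $x_\xi$ with $T_\xi/q^2\ge s$ are
$s$-separated. Hence the sum of $\cD(x_\xi,Cs)$ over $\xi$ and over the
dyadic $s$ in this range is $O(\cD(u))$. Suppose that weights
$\alpha_{\xi,s}$ are $O(1/q)$, except for $O(1)$ dyadic values of $s$ for
each $\xi$, where they are $O(L/q)$. Then $\sum\alpha_{\xi,s}^2\lesssim L^3$,
and by the Cauchy--Schwarz inequality
\[
\sum\alpha_{\xi,s}\Theta_\xi(s)\lesssim L^2+L^{3/2}\cD(u)^{1/2}\lesssim L^{7/2}.
\]
We call errors of this form \emph{negligible}.

For the rest of this proof restrict $\sigma_s$ to $\eta\le t\le1/\eta$,
and put $Z=\int t^2d\sigma_s$. Let
$\bar U(s)=\frac12(U(x_\xi+s)+U(x_\xi-s))$ and
\[
Y(s):=\frac1Z\int t\int_{-t/2}^{t/2}\bar U(se^\tau)\,d\tau\,d\sigma_s .
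\]
This is an average at scale $s$, and
\[
sY'(s)=\frac1Z\int t\,(U(y)-U(x))\,d\sigma_s .
\]
By \eqref{eq-U}, $|sY'(s)|\lesssim\Theta_\xi(s)$. More precisely,
\begin{equation}\label{eq-Y}
|sY'(s)|\le O(1/q)+Z^{-1/2}\Big(\int E^2\,d\sigma_s\Big)^{1/2}.
\end{equation}

Since $q\mid r$, the quantity $(r|I|)^{-1}\int_IG$ is an average at scale
$\ell_\xi$. Likewise $r^{-1}\int_{I_{r,k}}W_s*u$ is an average at scale
$s=T_\xi/(qr)$. We replace both by the corresponding values of $Y$. By
Step~1, up to negligible errors, $\cL^\sharp(u)$ plus the part of
$\cD(u)$ from $S^0$ is at least the sum over $\xi$ of
\[
\sum_{q\mid r,\ r\le\ell_\xi}2rJ_r\Big(Y\Big(\frac{T_\xi}{qr}\Big)-Y(\ell_\xi)\Big)
=\frac2q\int_{\ell_\xi}^{T_\xi/q^2}\big(\Lambda(s)+O(1)\big)Y'(s)\,ds,
\]
where $\Lambda(s)=\log(T_\xi/(q^2s))$. The term $O(1)$ is negligible. For
any constant $K$, so is the part of the integral outside
$K\ell_\xi\le s\le T_\xi/(Kq^2)$.

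\emph{Step 3: the remaining scales.} Let $S_\xi$ be the
$q$-neighbourhood of the set of pairs with $\eta\le t\le1/\eta$ and
$K\ell_\xi\le s\le T_\xi/(Kq^2)$. Take $K$ large in terms of $\eta$. The
entries of a pair in $S_\xi$ are within $O(s)$ of $x_\xi$ and at distance
$\asymp s$ from each other, with constants independent of $K$.

We claim that $S^0$ and the sets $S_\xi$ are pairwise disjoint. A pair in
$S_\xi\cap S_{\xi'}$ with $\xi\ne\xi'$ would give $s\asymp s'$ and
$|x_\xi-x_{\xi'}|\lesssim s$, whereas \eqref{eq-sep} gives
$|x_\xi-x_{\xi'}|\ge K\sqrt{ss'}$. A pair in $S_\xi$ with both entries
within $2\ell_{\xi'}$ of $x_{\xi'}$ would give
$Kq\le K\ell_\xi\lesssim\ell_{\xi'}$. Then $\xi\ne\xi'$ and
$|x_\xi-x_{\xi'}|\lesssim\ell_{\xi'}$, whereas \eqref{eq-sep} gives
$|x_\xi-x_{\xi'}|\ge\ell_{\xi'}^2/q\gtrsim K\ell_{\xi'}$. This proves the
claim.

A displacement by $q$ changes the distance within a pair of $S_\xi$ by a
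factor $1+O(1/K)$. Hence $\iint E^2\,d\sigma_s\,ds/s$, taken over the
present range of $s$, is at most $1+\eta$ times the part of $\cD(u)$ from
$S_\xi$. By \eqref{eq-Y},
\[
\frac{2\Lambda}q|sY'(s)|\le O\Big(\frac L{q^2}\Big)+\frac{(1+\eta)\Lambda^2}{Zq^2}
+\frac1{1+\eta}\int E^2\,d\sigma_s .
\]
We integrate against $ds/s$ and sum over $\xi$. Using $T_\xi\le\theta$
and \eqref{eq-sum}, we get
\[
\cL^\sharp(u)+\cD(u)\ge-\frac{1+\eta+o(1)}{48\pi^2Z}L^4 .
\]
By \eqref{eq-pi}, $Z\to\pi^2$ as $\eta\to0$.
\end{proof}

\begin{lemma}\label{lem-upper}
There is a profile $\Om+h$, with $h$ supported in $[-2\theta,2\theta]$
and $\|h\|_\infty\le\theta$, such that
\[
\cL(h)+\cD(h)\le-\Big(\frac1{48\pi^4}+o(1)\Big)L^4 .
\]
\end{lemma}

\begin{proof}
We use the fractions $\xi\in[\eta,1-\eta]$ with $q^3<\theta^{1-4\eta}$.
For these, $T_\xi\asymp\theta$. Put
\[
s_-=\theta^\eta\sqrt{\theta/q}\ge\theta^\eta q,\qquad s_+=\theta^{1-\eta}/q^2,\qquad
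\Lambda(s)=\log\frac\theta{q^2s},
\]
and define
\[
h_\xi(x)=\frac1{\pi^2q}\int_{s_-}^{s_+}\Lambda(s)\,\kappa\Big(\frac{|x-x_\xi|}s\Big)\frac{ds}s,\qquad
\mathcal G_\xi=\frac1{\pi^2q^2}\int_{s_-}^{s_+}\Lambda(s)^2\frac{ds}s .
\]
Let $h=\sum_\xi h_\xi$. We have $|h_\xi|\lesssim L^2/q$ and
$|h_\xi'(x)|\lesssim L/(q\max(s_-,|x-x_\xi|))$. By \eqref{eq-sep}, a
point lies in the support of at most one $h_\xi$ for each dyadic range of
$q$, and so in $O(L)$ supports in all. Thus $h'=o(1)$, and $\Om+h$ is a
profile of the required kind.

\emph{The linear term.} Apply Lemma~\ref{lem-bump}(2), with
$A\ge1/\eta$, to $w=\kappa(|x-x_\xi|/s)$ at the point $(x_\xi,s)$. Here
$M\gtrsim\theta^\eta q^2$, so $\mu=q$. Every $j$ in the definition of
$\delta$ is less than $q$, so $s\dist(j\xi,\ZZ)\ge\theta^\eta$ and
$\delta\lesssim1/q$. By $(*)$, the principal crossings that contribute
are those of slope $\xi$ with $r\le T_\xi/(qs)$, and $w=1$ on their
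intervals. Hence $\cL(w)=-2(\Lambda(s)+O(1))/q$, and
\begin{equation}\label{eq-Lh}
\cL(h)=-2\sum_\xi\mathcal G_\xi+O(L^3).
\end{equation}

\emph{The term $\cD(h)$.} Let $K=L^5$. For a pair $x<y$ and a fraction
$\xi$, put $X=\max(|x-x_\xi|,|y-x_\xi|)$. If $h_\xi(x)\ne h_\xi(y)$, then
$X\ge s_-$ and one of $x,y$ is within $2s_+$ of $x_\xi$. In that case we
call the pair \emph{close} for $\xi$ if $y-x<X/K$, \emph{far} if
$X>Ks_+$, and \emph{central} otherwise. A pair that is central for $\xi$
and $\xi'$ forces $|x_\xi-x_{\xi'}|\lesssim K^2\sqrt{s_+s_+'}$, so
$\xi=\xi'$ by \eqref{eq-sep}.

Write $v_\xi=h_\xi(y)-h_\xi(x)$. Choose $N\asymp L$ so that at most
$\eta N$ of the $v_\xi$ are non-zero for any pair. By convexity,
\begin{equation}\label{eq-split}
D\Big(a,\sum_\xi v_\xi\Big)\le\sum_{\xi:\text{ central}}(1-\eta)D\Big(a,\frac{v_\xi}{1-\eta}\Big)
+\sum_{\xi:\text{ close or far}}\frac1ND(a,Nv_\xi).
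\end{equation}
We estimate the three kinds of contribution for a fixed $\xi$.

For central and far pairs, fix one entry and average the other over $q$
consecutive points of its coset. For far pairs we average the entry near
$x_\xi$. By $(**)$, for the resulting $q$ values of $a$, the numbers
$k-a$ with $k\in\ZZ$ have at most $q\tau+O(1)$ members in any interval of
length $\tau$. For $1\le\alpha\le N$, the value $\alpha v_\xi$ varies by
at most $\theta^{-\eta/2}/q$ over these points. The description of $D$ as
$2\sum D_k$ now shows that the mean of $D(a,\alpha v_\xi)$ is at most
\[
V^2+O(V/q),\qquad V=\alpha|v_\xi|+\theta^{-\eta/2}/q .
\]
Moreover $J_{y-x}=(1+o(1))(x-y)^{-2}$ uniformly under these
displacements. So we may bound both contributions by integrating this
expression against $(1+o(1))\,dx\,dy/(x-y)^2$.

The far pairs have measure $O(1/K)$, and therefore contribute
$O(NL^4/(Kq^2))=O(1/q^2)$. The central pairs have measure $O(KL)$. For
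them $|v_\xi|\lesssim Lt/q$ in the coordinates $(s,t)$, and
$t\gtrsim1/K$ when the signs are equal. So the integral of $|v_\xi|/q$ is
$O(L^2\log K/q^2)$. By the Cauchy--Schwarz inequality and \eqref{eq-pi},
\[
\iint_{x<y}\frac{v_\xi^2}{(x-y)^2}\,dx\,dy\le\pi^2\int_0^\infty\big(sh_\xi'(x_\xi+s)\big)^2\frac{ds}s\le\mathcal G_\xi .
\]
The last step holds because $-\pi^2qs\,h_\xi'(x_\xi+s)$ is the
multiplicative convolution of $\Lambda\mathbf 1_{[s_-,s_+]}$ with a
probability measure. Hence the central pairs contribute at most
$(1+o(1))\mathcal G_\xi/(1-\eta)+O(L^2\log L/q^2)$.

Now consider the close pairs with $X\asymp s$ and $r=y-x\asymp R$, where
$s_-\lesssim s\lesssim s_+$ and $R\lesssim s/K$. For them
$|a_r(x)-r\xi|\asymp Rs/\theta$ and $|Nv_\xi|\lesssim V:=NLR/(qs)$. Since
$qs^2\gtrsim\theta^{1+2\eta}$, we have $V=o(Rs/\theta)$. So $D_k$ can be
non-zero only if $0<|kq-rp|\lesssim qRs/\theta$. This forces $R\ge q$,
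and leaves $O(R^2s/\theta)$ pairs $(r,k)$. For each of them,
$D_k\lesssim V$ on a set of $x$ of measure $O(V\theta/R)$, and $D_k=0$
elsewhere. The contribution is therefore
\[
\lesssim\frac1{NR^2}\cdot\frac{R^2s}\theta\cdot\frac{V^2\theta}R\lesssim\frac{L^3R}{q^2s},
\]
and its sum over dyadic $R$ and $s$ is $O(1/q^2)$.

Summing over $\xi$ and using \eqref{eq-Lh} and \eqref{eq-split}, we
obtain
\[
\cL(h)+\cD(h)\le-\Big(2-\frac1{1-\eta}+o(1)\Big)\sum_\xi\mathcal G_\xi+o(L^4).
\]
As in \eqref{eq-sum}, $L^{-4}\sum_\xi\mathcal G_\xi$ tends to a limit as
$\theta\to\infty$, and this limit tends to $1/(48\pi^4)$ as $\eta\to0$.
Letting $\eta\to0$ slowly with $\theta$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-min}]
The upper bound follows from \eqref{eq-Gamma},
Proposition~\ref{prop-expand} and Lemma~\ref{lem-upper}. For the lower
bound, let $\la$ be a minimizer and $u=f_\la-\Om$. By
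Proposition~\ref{prop-expand} and the upper bound,
$\cL(u)+\cD(u)\le O(L^2)$. The first estimate of
Proposition~\ref{prop-linear} then gives $\cD(u)\lesssim L^4$, and the
second gives $\cL(u)=\cL^\sharp(u)+O(L^{7/2})$. Now apply
Lemma~\ref{lem-lower}.
\end{proof}

\section{Theorem \ref{main-2}}\label{sec-2}

The minimum in \eqref{eq-Gamma} is over partitions of all sizes. We show
that prescribing the size costs very little.

\begin{lemma}\label{lem-size}
For every large $n$ there are $\theta\sim\sqrt n$ and a partition $\nu$
of $n$ such that
\[
2\log H(\nu)\le\Gamma(\theta)+2n\log\theta+O(\log n).
\]
\end{lemma}

\begin{proof}
By \eqref{eq-trivial}, the function $k\mapsto\min_{|\la|=k}2\log H(\la)$
grows faster than linearly. Take a supporting line at $n$ of its greatest
convex minorant, and call its slope $2\log\theta$. Then
\[
\Phi(\la):=2\log H(\la)-2|\la|\log\theta
\]
has a minimizer of size at most $n$ and one of size at least $n$. Since
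$k\log k-k$ is a convex minorant,
$\Gamma(\theta)+2n\log\theta\ge n\log n-n$. On the other hand,
$\Gamma(\theta)\le-\theta^2+O(\theta+1)$ for all $\theta>0$, by
Proposition~\ref{prop-min} and $\Gamma\le0$. Together these force
$\theta\sim\sqrt n$.

Represent the two minimizers by vectors as in \eqref{eq-rows}, with a
common $N\lesssim n$. Take a convex combination $z$ of these vectors
corresponding to size $n$. For $s\in[0,1)$ the vector
$(\lfloor z_i+s\rfloor)_i$ represents a partition. For uniform $s$, each
coordinate and each difference of coordinates is rounded to an adjacent
integer with the correct mean. As $\log y!$ and $-\log y$ are convex, the
mean of $\Phi$ is at most $\Gamma(\theta)$. So all these partitions are
minimizers. The extreme ones give minimizers $\la^-\subseteq\la^+$ with
$|\la^-|\le n\le|\la^+|$ and $\la_i^+-\la_i^-\in\{0,1\}$ for all $i$.

For $c\ge0$, let $\nu^c$ be obtained from $\la^-$ by adding the nodes of
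$\la^+/\la^-$ in the columns beyond $c$, and $\tilde\nu^c$ by adding the
others. Both are partitions. Let $Z_1$ and $Z_2$ be the sets of rows of
these two groups of nodes, and let $y$ be the vector of $\la^-$. For
$i\in Z_1$ and $j\in Z_2$ we have $\la_i^->\la_j^-$, so $i<j$ and
$y_i-y_j\ge j-i+1$. By \eqref{eq-rows},
\[
\Phi(\nu^c)+\Phi(\tilde\nu^c)-\Phi(\la^-)-\Phi(\la^+)
=2\sum_{i\in Z_1,\,j\in Z_2}J_{y_i-y_j}\lesssim\log N .
\]
As $\Phi(\tilde\nu^c)\ge\Gamma(\theta)$, it follows that
$\Phi(\nu^c)\le\Gamma(\theta)+O(\log n)$ for every $c$.

Choose $c\ge1$ with $|\nu^c|\le n\le|\nu^{c-1}|$. These two partitions
differ in column $c$ only, and every intermediate length of that column
gives a partition. By \eqref{eq-rows} for the conjugate partitions,
$\Phi$ is a convex function of this length. The intermediate partition of
size $n$ therefore has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-2}]
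Every partition $\la$ of $n$ satisfies
$2\log H(\la)\ge\Gamma(\sqrt n)+n\log n$. In the other direction we use
Lemma~\ref{lem-size} together with
\[
2n\log\theta-\theta^2+2\dd\theta\le n\log n-n-(\theta-\sqrt n)^2+2\dd\theta
\le n\log n-n+2\dd\sqrt n+\dd^2 .
\]
In both cases $L^4\sim\frac1{16}\log^4n$, so Proposition~\ref{prop-min}
gives
\[
\min_{|\la|=n}2\log H(\la)=n\log n-n+2\dd\sqrt n-\Big(\frac1{768\pi^4}+o(1)\Big)\log^4n .
\]
The theorem follows from the hook-length formula and Stirling's formula.
\end{proof}

\section{Theorems \ref{main-1} and \ref{main-3}}\label{sec-13}

\begin{proof}[Proof of Theorem~\ref{main-3}]
Let $\theta=\sqrt n$, and suppose that $\chi_\la(1)\ge b(\Sy_n)/2$. Put
$u=f_\la-\Om$ and $m_i=f_\la(i)$. By Theorem~\ref{main-2} and
Proposition~\ref{prop-expand}, $\cL(u)+\cD(u)\le O(L^4)$. Hence
$\cD(u)\lesssim L^4$ by Proposition~\ref{prop-linear}.

For $0\le t\le\frac12$ and integers $i<j$, put
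\[
a=\Om(j+t)-\Om(i+t),\qquad D^t_{ij}=D(a,m_j-m_i-a).
\]
This is a non-negative integer, and it vanishes only if
$|m_j-m_i-a|<1$. We have $\lfloor f_\la(i+t)+s\rfloor=m_i$ for
$0\le s<\frac12$. So averaging over roundings, as in
Lemma~\ref{lem-coercive}, gives $D[i+t,j+t]\ge\frac12D^t_{ij}$. By
Markov's inequality,
\begin{equation}\label{eq-good}
\sum_{i<j}J_{j-i}D^t_{ij}\le CL^4
\end{equation}
holds for at least half of all $t\in[0,\frac12]$, with an absolute
constant $C$. Some single $t$ therefore serves for at least half of the
partitions under consideration. It suffices to count the partitions
satisfying \eqref{eq-good} for a given $t$.

Cover $[-n,n]$ by consecutive blocks of length
$R=\lceil\theta^{1/4}/L\rceil$ with common endpoints. Call a block
\emph{bad} if $D^t_{ij}\ne0$ for some $i,j$ in it. By \eqref{eq-good},
there are $O(R^2L^4)$ bad blocks. Each has $O(n)$ possible positions and
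$2^R$ possible sequences of increments. On any other block
$m_i-\Om(i+t)$ has oscillation less than $1$, so
$m_i=\lfloor\Om(i+t)+s\rfloor$ there for some real $s$. This leaves
$O(R)$ possible sequences of increments. It leaves only one unless the
block is among the $O(\theta/R)$ that meet $[-2\theta-1,2\theta]$. The
logarithm of the number of partitions is thus
\[
O\Big(R^2L^4(R+L)+\frac{\theta L}R\Big)=O(\theta^{3/4}L^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-1}]
We have $\varepsilon(G)=|G|/b(G)^2-m(G)$, where $m(G)$ is the number of
irreducible characters of degree $b(G)$. An irreducible character of
$\Sy_n$ restricts to $\Al_n$ with at most two constituents, of equal
degree. Hence $b(\Sy_n)/2\le b(\Al_n)\le b(\Sy_n)$, and
Theorem~\ref{main-2} gives, for both groups,
\[
\log\frac{|G|}{b(G)^2}=2\dd\sqrt n-\Big(\frac1{768\pi^4}+o(1)\Big)\log^4n .
\]
Each irreducible character of $\Al_n$ of degree $b(\Al_n)$ lies under one
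of the characters counted in Theorem~\ref{main-3}. So
$m(G)\le\exp(O(n^{3/8}\log^2n))$ in both cases. This is
$o(|G|/b(G)^2)$, and the theorem follows.
\end{proof}

\end{document}
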